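# Zero-free functions that are not cyclic in $\ell^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every $p\in(1,\infty)$ other than $2$, the space $\ell^p_A$ of power series with $p$-summable coefficients contains a function that is bounded away from zero in the unit disc and is not cyclic. Brown and Shields asked whether a function that dominates a cyclic vector must be cyclic. In $\ell^p_A$ the answer is therefore yes only for $p=1$ and $p=2$. For $p<2$ our function is continuous on the closed disc and uniformly as close to $1$ as we wish, yet even its two-sided translates do not span $\ell^p(\mathbb Z)$. The proof builds the function together with a non-zero solution of the associated homogeneous convolution equation. We describe the construction, compare it with earlier ones, and apply it to translates in $L^p(\mathbb R)$ and to stable moving averages.

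## I. Introduction

A vector of $\ell^p$ is *cyclic* when the linear combinations of its translates are dense. In $\ell^p(\mathbb Z)$ all translates are allowed. In $\ell^p_A$ one uses only forward translates, that is, products with polynomials. Cyclicity means that a convolution filter can be undone in the limit, so it arises in Tauberian theory, in uniqueness for Wiener–Hopf equations and in linear prediction. For $p=1$ and $p=2$ it is described by the theorems of Wiener [1] and Beurling [2]. In both cases a function that stays away from zero is cyclic.

Much less is known for other exponents (see [3, 4]). Wiener expected the zero set of the Fourier transform to remain decisive. A first line of work gave sufficient conditions on the size of this set, for summable sequences or regular transforms [5, 6]. Lev and Olevskii [7] then showed that, for $1<p<2$, two summable sequences can have transforms with the same zeros although only one of them is cyclic in $\ell^p(\mathbb Z)$. Le Manach [8] obtained related results involving the logarithmic integral. In these examples, non-cyclicity is caused by zeros.

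A second line of work starts from Question 3 of Brown and Shields [9]: in a Banach space of analytic functions, if $g$ is cyclic and $|f|\ge |g|$, must $f$ be cyclic? The answer is yes in the Hardy and Bergman spaces, and in the Dirichlet space [10]. Borichev and Hedenmalm [11] found non-cyclic functions that lie in a Bergman space together with their inverses, but those inverses are necessarily unbounded. To our knowledge the question has remained open in $\ell^p_A$ for $p\ne1,2$, even when $g$ is constant.

This paper has two aims. We first answer the question of Brown and Shields negatively in all these spaces. We then show that, for $1<p<2$, no condition on the zeros of a continuous Fourier transform, not even their absence, guarantees cyclicity in $\ell^p(\mathbb Z)$. Both results come from one construction.

Section II fixes the notation and states the main theorem. Section III sets out the principles of the proof, Section IV selects the perturbations, and Section V carries out the iteration. Section VI relates the method to earlier work, Section VII gives applications, and Section VIII concludes. Two computations are placed in the appendices.

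## II. Cyclic vectors and the associated convolution equation

### A. The framework

Unless stated otherwise, $1<p<\infty$, $p\ne2$ and $1/p+1/q=1$. We write $\mathbb D$ for the unit disc and $\mathbb T$ for the unit circle, and we identify a sequence with the series $g=\sum_n\hat g(n)z^n$. We use the following notation:

- $\|g\|_s$ is the $\ell^s$ norm of the coefficients, and $\|g\|_{L^s}$ is the norm for normalized Lebesgue measure on $\mathbb T$.
- $W=\{g:\|g\|_1<\infty\}$ is the Wiener algebra, and $\mathcal O\subset W$ is the set of functions holomorphic near $\overline{\mathbb D}$.
- A *polynomial* is a trigonometric polynomial. Its degree is the largest $|n|$ with $\hat g(n)\neq0$.

One has $\|gh\|_s\le\|g\|_1\|h\|_s$. Moreover, if $g$ is a polynomial and $M>2\deg g$, then

$$\|g(z)h(z^M)\|_s=\|g\|_s\,\|h\|_s, \tag{1}$$

since each frequency of the product arises only once. Let $D_L=1+z+\dots+z^{L-1}$ and $F_L=|D_L|^2/L$ be the Dirichlet and Fejér kernels. We recall from [12] that

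$$\|D_L\|_{L^1}\le C\log(2L),\qquad \|D_L\|_{L^s}\le C_sL^{1-1/s}\quad(s>1). \tag{2}$$

### B. Non-uniqueness for a symbol without zeros

Given $f\in\ell^p_A$, consider the equation

$$\sum_{k\ge0}\hat f(n+k)\,c_k=0,\qquad\forall n\in\mathbb Z, \tag{3}$$

with unknown $c\in\ell^q$. If $c$ is a solution with $c_0=1$, the functional

$$\Lambda(g)=\sum_{k\ge0}\hat g(k)c_k$$

is bounded on $\ell^p(\mathbb Z)$. It vanishes on every $z^mf$, $m\in\mathbb Z$, and $\Lambda(1)=1$. Then $f$ is cyclic neither in $\ell^p_A$ nor in $\ell^p(\mathbb Z)$.

When $f\in W$ has no zero on $\mathbb T$, Wiener's lemma shows that (3) has only the trivial solution. Our main result is that this uniqueness is lost for $p$-summable kernels.

**Theorem 1.** *Let $1<p<\infty$, $p\neq2$ and $0<\varepsilon<1$. There exist $f\in\ell^p_A$ and a solution $c\in\ell^q$ of (3) such that*

$$c_0=1,\qquad \|f-1\|_p\le\varepsilon,\qquad |f|\ge1-\varepsilon\ \text{ on }\mathbb D .$$

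*In addition:*

- *if $p<2$, then $f$ is continuous on $\overline{\mathbb D}$ and $|f-1|\le\varepsilon$;*
- *if $p>2$, then $f$ can be chosen in the Hardy space $H^r$, for any prescribed $r<q$.*

**Corollary 1.** *Let $1\le p<\infty$. The implication "$g$ cyclic and $|f|\ge|g|$ on $\mathbb D$ $\Rightarrow$ $f$ cyclic" holds in $\ell^p_A$ if and only if $p=1$ or $p=2$.*

Indeed, the cyclic vectors of $\ell^1_A$ are the functions without zeros on $\overline{\mathbb D}$, and those of $\ell^2_A$ are the outer functions. Both properties pass from $g$ to $f$. For other $p$, take $f$ from Theorem 1 and $g=1-\varepsilon$.

**Remark (the case $p>2$).** Here $f$ is outer and $1/f\in H^\infty\subset\ell^p_A$, so $f$ is also an invertible non-cyclic element. The restriction $r<q$ is sharp. By the Hausdorff–Young inequality, $H^q$ embeds continuously and densely in $\ell^p_A$, so every outer function of $H^q$ is cyclic in $\ell^p_A$.

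## III. Construction of a solution: framework and main principles

With $S=\sum_{k\ge0}c_kz^{-k}$, equation (3) reads $fS=0$. We start from $f=S=1$ and perturb both factors repeatedly, so that the product of the two perturbations cancels part of the *defect* $fS$.

### A. Measuring the defect

For a polynomial $e$, let

$$N(e)=\inf\Big\{\sum_{i=1}^m\|a_i\|_p\|b_i\|_q:\ e=\sum_{i=1}^m a_ib_i\Big\},$$

where the $a_i$ and $b_i$ are polynomials. This is a finite-sum form of the norm of Figà-Talamanca [13]. It is a seminorm with $N(e)\le\|e\|_1$, so it extends continuously to $W$. The following properties are checked in Appendix A.

**Proposition 1.** *For $e,g,h\in W$ and $n\in\mathbb Z$:*

1. $|\hat e(n)|\le N(e)\le\|e\|_{L^1}$.
2. $N(gh)\le\|g\|_p\|h\|_q$ *and* $N(ge)\le\|g\|_1N(e)$.
3. *If $a,b,e$ are polynomials and $M>2\max(\deg a,\deg b)$, then*
$$N\big(a(z)b(z)e(z^M)\big)\le\|a\|_p\|b\|_qN(e).$$

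### B. A contraction inequality

We call $(u,v)$ a *dual pair* if $u=\sum_{k\ge1}u_kz^k$ and $v=\sum_{k\ge1}v_kz^{-k}$ are polynomials with

$$\|u\|_p=\|v\|_q=\sum_k u_kv_k=1 .$$

We show that subtracting a fixed multiple of $uv$ from $1$ always decreases $N$.

Let $Y$ equal $2$ with probability $1/3$ and $-1$ with probability $2/3$, and put $Z=|Y|^{p-1}\operatorname{sgn}Y$. Then

$$EY=0,\qquad EZ=\frac{2^{p-1}-2}{3}\ne0,\qquad \sigma:=E[YZ]=E|Y|^p=E|Z|^q .$$

The derivative of $t\mapsto E|Y+t|^p$ at $0$ is $p\,EZ$. We can therefore fix a small $t$ with $t\,EZ<0$ and $E|Y+t|^p<\sigma$. Set

$$\theta=\big(E|Y+t|^p/\sigma\big)^{1/p}<1,\qquad \beta=-t\,EZ/\sigma>0 .$$

Take independent copies $(Y_k,Z_k)$ of $(Y,Z)$ and form the random polynomials

$$A=\sum_k(Y_k+t)u_kz^k,\qquad B=\sum_kZ_kv_kz^{-k}.$$

Since $E[(Y_k+t)Z_l]=\sigma\mathbf 1_{k=l}+t\,EZ$, we have

$$E[AB]=\sigma(1-\beta uv).$$

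This expectation is a finite sum of products. By Hölder's inequality,

$$\sigma N(1-\beta uv)\le E\big[\|A\|_p\|B\|_q\big]\le\big(E|Y+t|^p\big)^{1/p}\sigma^{1/q}=\theta\sigma .$$

The constant coefficient of $1-\beta uv$ is $1-\beta$, so Proposition 1(1) also gives $\beta<2$. We have proved the following.

**Proposition 2.** *There are $\theta\in(0,1)$ and $\beta\in(0,2)$, depending only on $p$, such that every dual pair satisfies*

$$N(1-\beta uv)\le\theta .$$

### C. The elementary correction

From now on $r=\infty$ if $p<2$, and $r\in(1,q)$ is fixed if $p>2$. To correct a term $ab$ of the defect, we add to $f$ a function close to $a(z)u(z^M)$. The next statement, proved in Section IV, shows that this can be done while keeping $f$ away from zero.

**Proposition 3.** *Let $f\in\mathcal O$ have no zero on $\overline{\mathbb D}$, let $a,b$ be polynomials and let $0<\delta<1$. After replacing $(a,b)$ by $(z^{-n}a,z^nb)$ for a suitable $n\in\mathbb Z$, one can find a dual pair $(u,v)$, an integer $M>2\max(\deg a,\deg b)$ and $U\in\mathcal O$ such that*

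$$N(v)\le\delta,\qquad\|U-a(z)u(z^M)\|_p\le\delta, \tag{4}$$

$$\|U\|_{L^r}\le\delta,\qquad |f+U|\ge(1-\delta)|f|\ \text{ on }\overline{\mathbb D}. \tag{5}$$

The replacement changes neither $ab$ nor the norms of $a$ and $b$. The matching correction of $S$ is

$$V=-\beta\,b(z)v(z^M),$$

which has only negative frequencies. From (1), (4), (5) and Proposition 1,

$$\|U\|_p\le\|a\|_p+\delta,\qquad \|V\|_q\le2\|b\|_q,\qquad N(U)\le\delta,\qquad N(V)\le2\|b\|_q\,\delta . \tag{6}$$

Furthermore,

$$ab+UV=a(z)b(z)\,(1-\beta uv)(z^M)+\big(U-a(z)u(z^M)\big)V .$$

Propositions 1 and 2 then give

$$N(ab+UV)\le\theta\|a\|_p\|b\|_q+2\|b\|_q\,\delta . \tag{7}$$

Thus $U$ and $V$ are each negligible for $N$, while their product removes a fixed fraction of the cost of $ab$.

## IV. Selection of the corrections

### A. The case $p<2$

For $K$ a power of $2$, there is a Rudin–Shapiro polynomial $R=\sum_{k=0}^{K-1}\pm z^k$ with $\|R\|_{L^\infty}\le\sqrt{2K}$ [14]. Put

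$$P=zR(z)D_L(z^{3K}),\qquad u=(KL)^{-1/p}P,\qquad v=(KL)^{-1/q}\,\overline P .$$

Since $P$ has exactly $KL$ non-zero coefficients, all equal to $\pm1$, the pair $(u,v)$ is dual. Apply Proposition 1(3) with $a=1$, $b=\overline{zR}$ and $e=\overline{D_L}$, and then use Proposition 1(1) and (2). This gives

$$N(v)\le CL^{-1/q}\log(2L).$$

On the other hand,

$$\|u\|_{L^\infty}\le\sqrt2\,L^{1/q}K^{1/2-1/p}.$$

We first choose $L$ so that $N(v)\le\delta$. Since $1/2-1/p<0$, we can then choose $K$ so that

$$\|a\|_1\|u\|_{L^\infty}\le\delta\min\Big(1,\min_{\overline{\mathbb D}}|f|\Big).$$

For any $M>2\max(\deg a,\deg b)$, the polynomial $U=a(z)u(z^M)$ has only positive frequencies. It satisfies (4), and it satisfies (5) by the maximum principle.

### B. The case $p>2$

Here $U$ cannot be uniformly small, so we perturb $f$ multiplicatively. For $L\ge2$, take

$$u=\nu\sum_{k=1}^{L-1}\Big(1-\frac kL\Big)z^k,\qquad v_k=u_k^{\,p-1}, \tag{8}$$

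where $\nu\asymp L^{-1/p}$ is chosen so that $\|u\|_p=1$. This is a dual pair. On $\mathbb T$ we have $\operatorname{Re}u=\frac\nu2(F_L-1)\ge-\nu/2$. Hence, for a constant $\kappa>0$, multiplying $f$ by $1+\kappa u(z^M)$ hardly decreases its modulus anywhere.

This factor alone produces the amplitude $\kappa f$ in front of $u(z^M)$, whereas we need $a$. We adjust the amplitude with a second factor and define $U$ by

$$f+U=f\,e^{h}\,\big(1+\kappa u(z^M)\big). \tag{9}$$

The polynomial $h$ is small in $L^2$ and has almost non-negative real part. At the points $z^M=1$, near which $u(z^M)$ concentrates, it makes $\kappa fe^h$ close to $a$. Appendix B specifies $\kappa$ and $h$ and verifies (4) and (5).

## V. Description of the iteration

We now prove Theorem 1. Put $\theta'=(1+\theta)/2<1$ and let $\rho>0$ be a constant to be fixed below.

### A. One stage

Suppose that $f\in\mathcal O$ has no zero on $\overline{\mathbb D}$, that $S$ is a polynomial, and that $N(fS)<\tau$. A stage consists of four steps.

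- **Decompose the defect.** Choose a polynomial $e$ with $N(e)<\tau$ and $N(fS-e)<(1-\theta)\tau/4$. Write $e=\sum_{i=1}^ma_ib_i$, where the numbers $\tau_i=\|a_i\|_p\|b_i\|_q$ are positive and $\sum_i\tau_i<\tau$. Rescale the factors so that
$$\|a_i\|_p=\rho\,\tau_i^{1/p},\qquad \|b_i\|_q=\rho^{-1}\tau_i^{1/q}.$$

- **Correct the terms one at a time.** Start from $f^{(0)}=f$ and $S^{(0)}=S$. For $i=1,\dots,m$, apply Section III-C to $f^{(i-1)},a_i,b_i$ with a parameter $\delta_i$, and set
$$f^{(i)}=f^{(i-1)}+U_i,\qquad S^{(i)}=S^{(i-1)}+V_i .$$
By (5), $f^{(i)}$ has no zero on $\overline{\mathbb D}$. Each $\delta_i$ is chosen after everything that precedes it and may be as small as we wish. Let $f^+=f^{(m)}$ and $S^+=S^{(m)}$.

- **Estimate the new defect.** Expanding the products gives
$$f^+S^+=(fS-e)+\sum_i(a_ib_i+U_iV_i)+\sum_i\big(f^{(i-1)}V_i+S^{(i-1)}U_i\big).$$
By (6) and Proposition 1(2), the $i$th term of the last sum has $N$-norm at most
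$$\delta_i\big(2\|b_i\|_q\|f^{(i-1)}\|_1+\|S^{(i-1)}\|_1\big).$$
The bracket is known before $\delta_i$ is chosen. With (7), sufficiently small $\delta_i$ therefore give
$$N(f^+S^+)<\tfrac{1-\theta}4\tau+\theta\tau+\tfrac{1-\theta}4\tau=\theta'\tau . \tag{10}$$

- **Estimate the total correction.** Let $G=U_1+\dots+U_{i-1}$. Given $\eta>0$, choose a finite set $I$ outside which the coefficients of $G$ have $\ell^p$ norm at most $\eta$. By (6) and Proposition 1(1), every coefficient of $U_i$ is at most $\delta_i$ in modulus. Summing separately over $I$ and its complement,
$$\|G+U_i\|_p^p\le\big(\|G\|_p+|I|\delta_i\big)^p+\big(\|a_i\|_p+\delta_i+\eta\big)^p .$$
So the $p$th powers of the norms add, up to an arbitrarily small error. The same argument applies to the $V_i$ in $\ell^q$. Since $\sum_i\tau_i<\tau$, we can arrange that
$$\|f^+-f\|_p\le\rho\,\tau^{1/p},\qquad\|S^+-S\|_q\le2\rho^{-1}\tau^{1/q}. \tag{11}$$

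### B. Passing to the limit

Start from $f_0=S_0=1$, for which $N(f_0S_0)=1<2$. Repeating the stage yields pairs $(f_j,S_j)$ with

$$N(f_jS_j)<2\theta'^{\,j}.$$

We choose $\rho$ so that $\rho\sum_{j\ge0}(2\theta'^{\,j})^{1/p}\le\varepsilon$. We also require that the sum of all the parameters $\delta_i$, over all stages, be at most $\varepsilon$.

By (11), $f_j$ converges in $\ell^p_A$ to some $f$ with $\|f-1\|_p\le\varepsilon$, and $S_j$ converges in $\ell^q$ to some $S$. Only negative frequencies were added to $S_0$, so $S=\sum_{k\ge0}c_kz^{-k}$ with $c_0=1$. By Hölder's inequality and Proposition 1(1), for every $n\in\mathbb Z$,

$$\sum_{k\ge0}\hat f(n+k)c_k=\lim_{j\to\infty}\widehat{f_jS_j}(n)=0 .$$

This is (3).

By (5), $|f_j|\ge\prod(1-\delta_i)\ge1-\varepsilon$ on $\mathbb D$. This bound passes to $f$, because convergence in $\ell^p_A$ implies pointwise convergence in $\mathbb D$. Again by (5), the $f_j$ converge in $L^r$ and $\|f_j-1\|_{L^r}\le\varepsilon$. For $p<2$ this is uniform convergence on $\overline{\mathbb D}$, and for $p>2$ it gives $f\in H^r$. Theorem 1 is proved. $\blacksquare$

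## VI. Link with other approaches

The closest earlier result is that of Lev and Olevskii [7]. They construct a thin compact set that supports a distribution with coefficients in $\ell^q$, and their non-cyclic vector vanishes on that set. Their vectors are summable, which ours cannot be by Wiener's lemma, so neither theorem contains the other. In our construction the annihilator $S$ is not carried by zeros of $f$. What fails is the formal identity $S=f^{-1}(fS)$.

The positive results of [5, 6] avoid this difficulty through summability or regularity. For instance, a Hölder function of order greater than $|1/p-1/2|$ is a multiplier of $\ell^p$ [15]. If it has no zero on $\mathbb T$, its inverse is a multiplier too, and (3) has only the trivial solution. Continuity in Theorem 1 therefore cannot be improved to such a Hölder condition.

The idea of cancelling a defect by the product of two rapidly oscillating, concentrated perturbations comes from convex integration, in particular from the work of Modena and Székelyhidi [16] on the transport equation. What makes it apply here is Proposition 2. That inequality rests on the known fact that subtracting the mean is not a contraction of $L^p$ when $p\ne2$ (see [17]).

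## VII. Examples of application

### A. Closure of translates

Let $1<p<2$, and let $f$, $c$ and $\Lambda$ be as in Section II. For $g\in W$, the product $gf$ belongs to $\ell^p(\mathbb Z)$, and $\Lambda$ annihilates all its translates. Any closed subset of $\mathbb T$ is the zero set of some smooth $g$. Hence **every closed subset of $\mathbb T$, including the empty set, is the zero set of the continuous transform of a non-cyclic vector of $\ell^p(\mathbb Z)$.**

The example also transfers to Wiener's original setting. Let $\kappa_0(x)=e^{-x}\mathbf 1_{x\ge0}$ and

$$F(x)=\sum_{n\ge0}\hat f(n)\kappa_0(x-n),\qquad G(x)=\sum_{k\ge0}c_k\mathbf 1_{[k,k+1)}(x).$$

Then $F\in L^p(\mathbb R)$, $G\in L^q(\mathbb R)$ and $G\ne0$. The Fourier transform of $F$ is $f(e^{-i\omega})/(1+i\omega)$. With $\Phi(y)=\int_0^1\kappa_0(x+y)\,dx$, equation (3) gives

$$\int F(x+y)G(x)\,dx=\sum_{j\in\mathbb Z}\Phi(y-j)\sum_{k\ge0}\hat f(j+k)c_k=0$$

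for every $y$. The double series converges absolutely by Hölder's inequality. Thus **for $1<p<2$ there is a function in $L^p(\mathbb R)$ whose Fourier transform is continuous and nowhere zero, but whose translates do not span $L^p(\mathbb R)$.**

### B. Stable moving averages

Let $1<p<2$, let $(\xi_n)$ be independent, identically distributed, isotropic complex $p$-stable variables, and put

$$X_n=\sum_{k\ge0}\hat f(k)\xi_{n-k}.$$

A sum $\sum_k\alpha_k\xi_k$ has the law of $\|\alpha\|_p\,\xi_0$, so convergence in probability of such sums is convergence of their coefficients in $\ell^p$. By Theorem 1, $\xi_0$ is not a limit in probability of linear combinations of the $X_n$, even if future values are allowed. Yet the transfer function is causal, continuous and within $\varepsilon$ of $1$. For Gaussian noise, any such filter is invertible.

## VIII. Conclusion and prospects

We have shown that a lower bound on the modulus implies cyclicity in $\ell^p_A$ only for $p=1$ and $p=2$. This settles the domination question of Brown and Shields on the whole scale $1\le p<\infty$. For $1<p<2$, it also shows that Wiener's non-vanishing condition is not sufficient for the translates to span, even when the transform is continuous.

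Two questions remain. For $p<2$, the construction gives no control of $1/f$ in $\ell^p_A$, and we do not know whether both $f$ and $1/f$ can belong to that space. We also do not know whether $f$ can be Hölder continuous of some order at most $1/p-1/2$.

## Appendix A. Proof of Proposition 1

For polynomials, the bound $|\hat e(n)|\le N(e)$ follows from Hölder's inequality. The first inequality in (2) is the definition of $N$, and the second follows from $\|ga_i\|_p\le\|g\|_1\|a_i\|_p$. All three extend to $W$ by continuity.

For (3), if $e=\sum_ia_ib_i$, then

$$a(z)b(z)e(z^M)=\sum_i\big[a(z)a_i(z^M)\big]\big[b(z)b_i(z^M)\big],$$

and identity (1) of Section II-A applies to each bracket.

It remains to prove that $N(e)\le\|e\|_{L^1}$. For $\zeta\in\mathbb T$,

$$N\big(F_L(\bar\zeta z)\big)\le L^{-1}\|D_L\|_p\|D_L\|_q=1 .$$

The Fejér mean $e_L(z)=\int_{\mathbb T}e(\zeta)F_L(\bar\zeta z)\,dm(\zeta)$ is an integral in a finite-dimensional space of polynomials, so $N(e_L)\le\|e\|_{L^1}$. Finally, $e_L\to e$ in $W$. $\blacksquare$

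## Appendix B. Proof of Proposition 3 for $p>2$

**The amplitude.** The set $a(\mathbb T)$ has zero area. We can therefore choose $\lambda\in\mathbb C$ with $|\lambda|<\delta/3$ such that $a+\lambda$ has no zero on $\mathbb T$. Then

$$(a+\lambda)/f=z^ne^{\gamma_0}$$

for an integer $n$ and some $\gamma_0\in C^\infty(\mathbb T)$. Replace $(a,b)$ by $(z^{-n}a,z^nb)$. Approximate $\gamma_0$ in $W$ by a polynomial and add a real constant. This gives $\kappa>0$ and a polynomial $\gamma$ with

$$\operatorname{Re}\gamma\ge0\ \text{ on }\mathbb T,\qquad\|a-\kappa fe^\gamma\|_1<\delta/3 . \tag{12}$$

Put $\Gamma=\|\gamma\|_1$ and fix $M>2\max(\deg a,\deg b,\deg\gamma)$.

**The polynomial $h$.** Let $H_m=\sum_{k=1}^m1/k$ and

$$\chi(z)=\frac1{H_m}\sum_{k=1}^m\frac{z^k}k,\qquad h(z)=\gamma(z)\chi(z^M).$$

Then $\chi(1)=\|\chi\|_1=1$ and $\|\chi\|_{L^2}\le2/H_m$. Moreover, $h$ has only positive frequencies and $\|h\|_1\le\Gamma$.

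The partial sums of $\sum k^{-1}\sin kt$ are uniformly bounded, and those of $\sum k^{-1}\cos kt$ are uniformly bounded below [12]. Together with $\operatorname{Re}\gamma\ge0$, this gives

$$\operatorname{Re}h\ge-C\Gamma/H_m$$

on $\mathbb T$, and hence on $\overline{\mathbb D}$. Since $|e^h-1|\le e^\Gamma|h|$ on $\mathbb T$, we also have

$$\|f(e^h-1)\|_{L^2}\le2\|f\|_1\Gamma e^\Gamma/H_m .$$

We fix $m$ so large that

$$|e^h|\ge1-\delta/2\ \text{ on }\overline{\mathbb D},\qquad\|f(e^h-1)\|_{L^2}\le\delta/3 . \tag{13}$$

**The dual pair.** Take $(u,v)$ from (8). The sequences $(u_k)$ and $(v_k)$ are non-negative and non-increasing, with $u_1\le CL^{-1/p}$ and $v_1\le CL^{-1/q}$. Abel summation and the bounds (2) of Section II-A give

$$\|u\|_{L^r}\le C_rL^{1/q-1/r},\qquad N(v)\le\|v\|_{L^1}\le CL^{-1/q}\log(2L).$$

Monotonicity also gives $\|(1-z)u\|_1=2u_1$. Since $r<q$, all three quantities tend to $0$ as $L\to\infty$. In particular, $N(v)\le\delta$ for large $L$.

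**Verification of (5).** Define $U\in\mathcal O$ by (9). On $\overline{\mathbb D}$,

$$|f+U|\ge(1-\delta/2)(1-\kappa\nu/2)\,|f|,$$

which is at least $(1-\delta)|f|$ for large $L$. Next,

$$U=f(e^h-1)+\kappa fe^hu(z^M).$$

Since $r<2$, it follows from (13) that

$$\|U\|_{L^r}\le\delta/3+\kappa\|f\|_1e^\Gamma\|u\|_{L^r},$$

which is at most $\delta$ for large $L$.

**Verification of (4).** Write

$$U-a\,u(z^M)=f(e^h-1)+(\kappa fe^\gamma-a)\,u(z^M)+\kappa f(e^h-e^\gamma)\,u(z^M).$$

The first term has $\ell^p$ norm at most $\delta/3$, by (13) and because $p>2$. The second has $\ell^p$ norm at most $\delta/3$, by (12).

For the third term, $\chi(1)=1$ implies $\chi-1=(1-z)\chi_1$ for a polynomial $\chi_1$ that does not depend on $L$. We also have

$$e^h-e^\gamma=\gamma(z)\big(\chi(z^M)-1\big)\int_0^1e^{sh+(1-s)\gamma}\,ds,$$

and the integral has norm at most $e^\Gamma$ in $W$. The third term therefore has $\ell^1$ norm at most

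$$\kappa\|f\|_1\,\Gamma e^\Gamma\,\|\chi_1\|_1\,\|(1-z)u\|_1 ,$$

which is less than $\delta/3$ for large $L$. This proves (4) and completes the proof. $\blacksquare$
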